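\documentclass[11pt,twoside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\ve}{\varepsilon}
\newcommand{\musrb}{\mu_{\rm SRB}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Fix}{\operatorname{Fix}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Equilibrium measures for billiards in every dimension]{Equilibrium measures for typical Sinai billiards\\ in every dimension}
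\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The known constructions of measures of maximal entropy for finite horizon Sinai billiards are confined to the plane. We treat billiards on the torus $\mathbb T^d$ for every $d\geq 2$. For almost every smooth table, we prove that each H\"older potential, for the collision map or for the flow, has a unique equilibrium state. This measure is Bernoulli, adapted and fully supported, and it is exponentially mixing for the map. In particular, the map and the flow have unique measures of maximal entropy. We also prove that the pressure of the map is analytic, and that the periodic orbits of the flow obey the Margulis asymptotics $e^{ht}/ht$. No condition is imposed on the size of the potential, on the recurrence to singularities or on their complexity. Instead, we show that for almost every table the itineraries passing exponentially close to a tangency are exponentially rare, for all potentials at once.
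\end{abstract}
\maketitle

\section{Introduction}

\subsection{Billiards and equilibrium states}

Let $d\geq2$, and let $B_1,\dots,B_D\subset\R^d$ be compact convex bodies with $C^\infty$ boundaries and positive definite second fundamental forms. Their $\Z^d$-translates, called \emph{scatterers}, are assumed pairwise disjoint. Removing their interiors from $\mathbb T^d$ leaves a Sinai billiard \emph{table} $Q$. All our tables have \emph{finite horizon}: every line in $\R^d$ meets the interior of a scatterer. Motion at unit speed with specular reflections defines the billiard flow $\phi_t$, and the passage from one collision to the next defines the collision map $T$, which preserves a smooth probability measure $\musrb$. For $d=3$ this is the periodic form of Lorentz's model for an electron in a metal. The dynamics is uniformly hyperbolic, but tangential collisions make $T$ discontinuous and the derivative of $\phi_t$ unbounded, so the classical theory of equilibrium states does not apply.

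For planar tables, much of that theory has now been recovered. Baladi and Demers \cite{BD} constructed the unique measure of maximal entropy (MME) of $T$ under a condition of sparse recurrence to the singularities. Under a stronger condition, Demers and Korepanov \cite{DK} showed that it mixes polynomially. Carrand \cite{C1} treated piecewise H\"older potentials $g$ satisfying a lower bound on $P(T,g)-\sup g$ and a condition of small singular pressure, and lifted the resulting measures to the flow. This led to the MME of the flow in \cite{BCD}, again under a recurrence condition. Climenhaga and Day \cite{CD} have since proved that the collision map of every planar table has a unique MME. See also \cite{C2,LOP} and the survey \cite{DL}.

These works use the dimension in an essential way. In the plane, a singularity curve cuts an unstable curve at a single point, and the number of singularity curves of $T^n$ through a point grows linearly in $n$. For $d\geq3$, the trace of a singularity on an unstable manifold is a hypersurface, which may carry entropy of its own. The singularities of the iterates are not smooth \cite{BCST}, and their complexity can grow exponentially \cite{BT2}. Even for $\musrb$, the published proofs of ergodicity and exponential mixing assume algebraic scatterers or a complexity bound \cite{BCST,BBT,BT1}. Beyond $\musrb$, there are upper bounds on the entropy and on the number of periodic orbits \cite{St1,BFK}, and a symbolic coding of adapted measures \cite{ALP}. We know of no earlier proof of existence or uniqueness of the MME for any finite horizon table with $d\geq3$.

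In this paper, we prove existence and uniqueness of equilibrium states in every dimension, for almost every table and all H\"older potentials.

\subsection{Statement of main results -- Organization of the paper}

We identify a table with the $D$-tuple of support functions of $B_1,\dots,B_D$. Tables then form an open subset of $C^\infty(S^{d-1})^D$. Let $V_q$ be the finite-dimensional subspace of $D$-tuples of polynomials of degree at most $q$.

\begin{definition}
A property holds for \emph{almost every table} if each table $Q_0$ has a neighbourhood $\cU$ and an integer $q$ such that, for every $Q\in\cU$, the property holds for Lebesgue-almost every table in $(Q+V_q)\cap\cU$.
\end{definition}

This is a local form of prevalence \cite{HSY}. In particular, the tables having such a property are dense in the $C^\infty$ topology.

A function on the phase space of $T$ is \emph{piecewise H\"older} if, for each pair of scatterers $(a,b)$, its restriction to the flights from $a$ to $b$ is a H\"older function of the two endpoints. The flight time $\tau$ is an example. An \emph{equilibrium state} for $g$ is an invariant probability measure attaining
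\[
P(T,g)=\sup_\nu\Big\{h_\nu(T)+\int g\,d\nu\Big\},
\]
the supremum being over all invariant Borel probability measures. The definition for $\phi_t$ is analogous. The \emph{margin} $m$ of a flight from $a$ to $b$ is the smaller of two numbers: the cosine of its angle with the normal to $a$, and its distance to the scatterers other than $a$ and $b$. A measure is \emph{adapted} if $\log m$ is integrable.

\begin{theorem}\label{thm:map}
Let $d\geq2$. Almost every table has the following properties. Every piecewise H\"older potential $g$ has a unique equilibrium state $\mu_g$ for $T$, and:
\begin{enumerate}
\item[(i)] $\mu_g$ is Bernoulli, with exponential decay of correlations for piecewise H\"older observables;
\item[(ii)] $\mu_g$ has full support, and $\mu_g(m\leq\ve)\leq C\ve^\alpha$ for some $C,\alpha>0$, so $\mu_g$ is adapted;
\item[(iii)] $t\mapsto P(T,g+tg')$ is real analytic on $\R$ for every piecewise H\"older $g'$.
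\end{enumerate}
In particular $T$ has a unique MME. If $h_*$ is its entropy, then for some $\ve>0$,
\begin{equation}\label{eq:fix}
\#\Fix T^n=e^{nh_*}+O(e^{n(h_*-\ve)}).
\end{equation}
\end{theorem}

\begin{theorem}\label{thm:flow}
For the same tables, every H\"older function on $Q\times S^{d-1}$ has a unique equilibrium state for $\phi_t$. It is Bernoulli and fully supported, and $\log\|D\phi_t\|$ is integrable with respect to it. In particular $\phi_t$ has a unique MME. If $h$ is its entropy, the number of primitive periodic orbits of length at most $t$ is asymptotic to $e^{ht}/ht$ as $t\to\infty$.
\end{theorem}

Both theorems hold for every table satisfying a Diophantine condition (Definition~\ref{def:dioph}). This condition plays the role of the small singular pressure of \cite{C1}, but it does not involve the potential. We do not verify it for any explicitly given table. In particular, our results apply to almost every small deformation of a table with spherical scatterers, but we do not know whether they hold for the spheres themselves.

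In Section~\ref{sec:chains}, we write the reflection law as a system of equations which remains smooth and invertible at tangencies. The monotone quadratic form behind this goes back to Sinai and Chernov \cite{SC}, and convexity of the length is a standard tool for dispersing billiards \cite{BFK,St2}. Section~\ref{sec:dioph} contains the main new ingredient: no tangency of an infinite trajectory persists to infinite order under all deformations of the table (Proposition~\ref{prop:nondeg}). A first moment argument, in the spirit of the transversality method \cite{PS}, then shows that almost every table is Diophantine (Theorem~\ref{thm:ae}).

In Section~\ref{sec:cuts}, we code every invariant measure of a Diophantine table by a graph with finitely many vertices, whose long edges have exponentially small weight. This construction is related to those of \cite{Y1,Bu,Cl}. Section~\ref{sec:irred} proves irreducibility and aperiodicity. The local ergodic theorems quoted above are not directly available, and we replace them by an argument on sets of finite perimeter. Theorem~\ref{thm:map} is proved in Section~\ref{sec:measure}, and Theorem~\ref{thm:flow} in Section~\ref{sec:flow}.

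\section{Chains, Stability and Shadowing}\label{sec:chains}

In this section, we fix a table $Q_0$ and a neighbourhood $\cU$ of it, which will be shrunk finitely many times. All constants are uniform over $\cU$.

\subsection{Chains and trajectories}

We work in $\R^d$, modulo $\Z^d$. Let $H_a$ be the support function of a scatterer $a$, extended to be homogeneous of degree one. The point of $\partial a$ with outer normal $\bn$ is $\nabla H_a(\bn)$, and $\nabla^2H_a(\bn)$ is positive definite on $\bn^\perp$.

By compactness, free flights are shorter than some $\tau_{\max}$. A \emph{letter} is an ordered pair of distinct scatterers, modulo translation, whose distance in $Q_0$ is at most $\tau_{\max}+1$. Letters form a finite alphabet $\cA$. A \emph{chain} is a sequence $(a_j,\bn_j)_{j\in\Z}$ of scatterers and unit vectors such that each $w_j=(a_j,a_{j+1})$ is a letter. Its \emph{itinerary} is $w=(w_j)\in\cA^\Z$. We set
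\[
x_j=\nabla H_{a_j}(\bn_j),\quad \tau_j=|x_{j+1}-x_j|,\quad v_j=\frac{x_{j+1}-x_j}{\tau_j},\quad c_j=\ip{\bn_j}{v_j},\quad E_j=v_j-\iota_jv_{j-1},
\]
where $\iota_j$ is the reflection in $\bn_j^\perp$. The $\tau_j$ are bounded away from $0$ and $\infty$. The margin $m_j$ is the minimum of $c_j$ and the distance from $[x_j,x_{j+1}]$ to the scatterers other than $a_j,a_{j+1}$. It is a Lipschitz function of $(\bn_j,\bn_{j+1})$.

A chain is a \emph{solution} if all the defects $E_j$ vanish, or equivalently
\begin{equation}\label{eq:kick}
v_j-v_{j-1}=2c_j\bn_j\qquad\text{for all }j.
\end{equation}
A solution is a \emph{trajectory} if all $c_j\geq0$ and no segment $[x_j,x_{j+1}]$ meets the interior of a scatterer. Thus a tangency may or may not be recorded as a collision. A solution with all $m_j>0$ is a trajectory without tangencies, and we call it \emph{regular}. The itineraries of trajectories form a closed set $X\subset\cA^\Z$, invariant under the shift $\sigma$.

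There are $K$ and $c_*>0$ such that any $K$ consecutive collisions of a trajectory include one with $c_j\geq c_*$. Otherwise, by \eqref{eq:kick}, a limit of trajectories would be a line avoiding the interiors of all scatterers. A \emph{$\delta$-chain} is a chain with $|E_j|\leq\delta$ and $c_j\geq-\delta$ for all $j$, in which any $2K$ consecutive indices include one with $c_j\geq c_*-\delta$. We call such an index \emph{steep}. Slightly negative $c_j$ are allowed in order to continue solutions smoothly through tangencies.

\subsection{The linearized reflection law}

Let $\Pi_j$ be the orthogonal projection onto $v_j^\perp$, and $A_j=\nabla^2H_{a_j}(\bn_j)$. A variation $\dot\bn_j\in\bn_j^\perp$ of the normals gives $\dot x_j=A_j\dot\bn_j$ and
\begin{equation}\label{eq:lin}
\dot v_j=\frac{\Pi_j(\dot x_{j+1}-\dot x_j)}{\tau_j},\qquad
\dot E_j=\dot v_j-\iota_j\dot v_{j-1}+2\ip{\dot\bn_j}{v_{j-1}}\bn_j+2\ip{\bn_j}{v_{j-1}}\dot\bn_j.
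\end{equation}
The operator $(\cL\dot\bn)_j=\Pi_j\dot E_j$ is tridiagonal, with blocks of size $d-1$. For an interval $I\subset\Z$, let $\cL_I$ be its restriction to the rows and columns in $I$.

\begin{lemma}\label{lem:linear}
There are $\delta_0,C>0$ and $\theta_0<1$ such that, for every $\delta_0$-chain and every interval $I$, the operator $\cL_I$ is invertible on $\ell^\infty$ and $|\cL_I^{-1}(i,j)|\leq C\theta_0^{|i-j|}$. The same holds, with other constants, if the $A_j$ are replaced by any uniformly bounded and uniformly positive symmetric operators.
\end{lemma}

\begin{proof}
Consider a $\delta$-chain and a finitely supported $\dot\bn$ with support in $I$. Write $\|\cdot\|$ for the $\ell^2$ norm. Since $\dot x_j\perp\bn_j$ and $\ip{\bn_j}{v_{j-1}}=-c_j+O(\delta)$, \eqref{eq:lin} gives
\begin{align}
\ip{\dot x_j}{\dot E_j}&=\ip{\dot x_j}{\dot v_j-\dot v_{j-1}}-2(c_j+O(\delta))\ip{\dot x_j}{\dot\bn_j},\label{eq:tan}\\
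\ip{\bn_j}{\dot E_j}&=\ip{\bn_j}{\dot v_j+\dot v_{j-1}}+2\ip{\dot\bn_j}{v_{j-1}}.\label{eq:nor}
\end{align}
Also $\|\dot E-\cL\dot\bn\|\leq C\delta\|\dot\bn\|$, because $E_j$ is a difference of two unit vectors which are $\delta$-close. Summation by parts gives $\sum_j\ip{\dot x_j}{\dot v_j-\dot v_{j-1}}=-\sum_j\tau_j|\dot v_j|^2$. So \eqref{eq:tan} yields
\[
\mathcal H:=\sum_j\big(|\dot v_j|^2+\max(c_j,0)|\dot\bn_j|^2\big)\leq C\|\dot\bn\|\,\|\cL_I\dot\bn\|+C\delta\|\dot\bn\|^2 .
\]
The transverse displacements propagate according to
\begin{equation}\label{eq:prop}
\Pi_j\dot x_{j+1}=\Pi_j\dot x_j+\tau_j\dot v_j,\qquad |\Pi_j\dot x_j|=|\Pi_{j-1}\dot x_j|+O(\delta|\dot x_j|).
\end{equation}
Starting from the last steep index before $j$, we get $\sum_j|\Pi_{j-1}\dot x_j|^2\leq C\mathcal H+C\delta^2\|\dot\bn\|^2$. Next,
\[
\ip{\dot\bn_j}{A_j\dot\bn_j}=\ip{\dot\bn_j}{v_{j-1}}\ip{\dot x_j}{v_{j-1}}+\ip{\dot\bn_j}{\Pi_{j-1}\dot x_j},
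\]
so $|\dot\bn_j|\leq C|\ip{\dot\bn_j}{v_{j-1}}|+C|\Pi_{j-1}\dot x_j|$. Bounding the first term by \eqref{eq:nor}, we obtain
\[
\|\dot\bn\|^2\leq C\big(\mathcal H+\|\cL_I\dot\bn\|^2+\delta^2\|\dot\bn\|^2\big).
\]
For small $\delta$, this gives $\|\dot\bn\|\leq C\|\cL_I\dot\bn\|$.

For finite $I$, the square matrix $\cL_I$ therefore has a uniformly bounded inverse. Conjugation by the weight $e^{\pm\ve j}$ changes a tridiagonal operator by $O(\ve)$, so the entries of the inverse decay exponentially. Infinite intervals follow by exhaustion.
\end{proof}

\subsection{Stability and shadowing}

We decrease $\delta_0$ if necessary.

\begin{lemma}[Stability]\label{lem:stab}
There is $\theta<1$ such that two $\delta_0$-chains of the same table, whose itineraries agree on an interval $I$, satisfy
\[
|\bn_j-\bn_j'|\leq C\theta^{\dist(j,\Z\smallsetminus I)}+C\sum_{i\in I}\theta^{|i-j|}\big(|E_i|+|E_i'|\big),\qquad j\in I.
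\]
\end{lemma}

\begin{proof}
First consider two $0$-chains with the same itinerary, and put $q_j=\ip{x_j-x_j'}{v_j-v_j'}$. By \eqref{eq:kick},
\begin{equation}\label{eq:mono}
q_j-q_{j-1}=\tfrac12(\tau_{j-1}+\tau_{j-1}')|v_{j-1}-v_{j-1}'|^2+2\ip{x_j-x_j'}{c_j\bn_j-c_j'\bn_j'}.
\end{equation}
Both terms are nonnegative, the second by convexity of $a_j$. As $q_j$ is bounded, $v_j-v_j'\to0$ when $|j|\to\infty$. Hence $q_j\to0$ at both ends, and $q_j\equiv0$. So $v_j=v_j'$ for all $j$, and $x_j=x_j'$ at steep indices by strict convexity. Since $x_{j+1}$ is the first point of $a_{j+1}$ on the ray $(x_j,v_j)$, the two chains coincide.

By compactness, given $\eta>0$, we can therefore choose $\delta_0$, $\cU$ and $k$ so that the chains in the statement are $\eta$-close on the interval $I'$ obtained by trimming $k$ indices from the ends of $I$. Write $\bn_j'=\exp_{\bn_j}z_j$ there. By Taylor's formula,
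\[
|(\cL_{I'}z)_j|\leq C(|E_j|+|E_j'|)+C\eta\max_{|i-j|\leq1}|z_i|,
\]
with an additional bounded term at the ends of $I'$. Apply Lemma~\ref{lem:linear}, with $\theta_0<\theta<1$. For small $\eta$ the second term is absorbed.
\end{proof}

In particular, each $w\in X$ is the itinerary of exactly one trajectory, which depends on $w$ in a H\"older way. We identify the two. Piecewise H\"older functions extend to H\"older functions on $X$.

Near a given $\delta_0$-chain, the reflection law is equivalent to the equations $\Pi_jE_j=0$, with $\Pi_j$ frozen. These define a smooth map on a ball of $\ell^\infty$, with uniformly bounded derivatives. Lemma~\ref{lem:linear} and the implicit function theorem, in $\ell^\infty$ with or without exponential weights, give the following.

\begin{lemma}[Shadowing]\label{lem:shadow}
There is $\delta_1>0$ with the following properties.
\begin{enumerate}
\item[a)] Every $\delta_1$-chain is within $C\sup_j|E_j|$ of a solution with the same itinerary. This solution continues to all tables in a neighbourhood of fixed size, and remains a $\delta_0$-chain. For fixed $q$, the continuation along $V_q$ is $C^\infty$, with uniform bounds on each derivative.
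\item[b)] If the normals $\bn_0,\bn_n$ of a trajectory are moved by at most $\ve\leq\delta_1$, the equations $E_1=\dots=E_{n-1}=0$ have a solution in which $\bn_j$ moves by at most $C\ve\theta^{\min(j,n-j)}$.
\end{enumerate}
\end{lemma}

\section{Singular Words and Diophantine Tables}\label{sec:dioph}

In this section, we introduce the Diophantine condition and prove that it is typical.

Given $\vartheta\in(0,1)$, a word of length $2k+1$ is \emph{singular of radius $k$} if it equals $w_{[-k,k]}$ for some $w\in X$ with $m_0(w)\leq\vartheta^k$. Let $\cB_k=\cB_k(Q,\vartheta)$ be the set of these words. A \emph{weight} is a nonnegative function $\Psi$ on finite words over $\cA$ such that $\Psi(\emptyset)=1$, $\Psi(uu')\leq\Psi(u)\Psi(u')$, and
\[
P(\Psi):=\lim_{n\to\infty}\frac1n\log\sum_{|u|=n}\Psi(u)>-\infty .
\]

\begin{definition}\label{def:dioph}
A table is \emph{Diophantine} if for each $\vartheta\in(0,1)$ there is $\kappa>0$ such that, for every weight $\Psi$,
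\[
\limsup_{k\to\infty}\frac1{2k+1}\log\sum_{u\in\cB_k}\Psi(u)\leq P(\Psi)-\kappa .
\]
\end{definition}

\begin{theorem}\label{thm:ae}
Almost every table is Diophantine.
\end{theorem}

The natural way to destroy a tangency is to push the scatterer at the point of tangency. However, an infinite trajectory may come back to this point, and the effects of its different visits may cancel at first order. The next proposition shows that they cannot cancel at all orders.

\begin{proposition}\label{prop:nondeg}
Consider a trajectory of $Q_0$ with $c_0=0$. Let $f(\xi)$ be the value of $c_0$ on its continuation to the table $Q_0+\xi$. Then some derivative of $f$ at $0$, of order at least one, is nonzero.
\end{proposition}

\begin{proof}
Let $j_-<0<j_+$ be the indices closest to $0$ with $c_j>0$. The points $x_{j_-},\dots,x_{j_+}$ lie on one segment, which avoids the interiors of the scatterers. Apart from $x_0$, none of them is congruent to $x_0$ modulo $\Z^d$: otherwise translates of a part of this segment would fill a line, contradicting finite horizon. We can therefore choose $\xi\in C^\infty(S^{d-1})^D$ which equals $1$ at $(a_0,\bn_0)$ and vanishes near $(a_j,\bn_j)$ for the other $j\in[j_-,j_+]$. Call an index $j\in\Z$ \emph{marked} if $x_j$ is congruent to $x_{j_-}$ or $x_{j_+}$.

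\smallskip\noindent\emph{Step 1. Large curvature at the marked points.}
For $s<1$, let $A^s_j=(1-s)A_j$ if $j$ is marked, and $A_j^s=A_j$ otherwise. By Lemma~\ref{lem:linear}, the linear system $\dot E=0$ given by \eqref{eq:lin}, with
\[
\dot x_j=A_j^s\dot\bn_j+\nabla\xi(\bn_j),
\]
has a unique bounded solution. Let $F(s)=\dot c_0$ be the corresponding variation of $c_0$. The system is affine in $s$, so $F$ is real analytic on $(-\infty,1)$. We show that $F(s)<0$ for $s$ close to $1$. The constants below are uniform in $s\in[0,1)$.

Linearizing \eqref{eq:kick} gives
\begin{equation}\label{eq:dkick}
\dot v_j-\dot v_{j-1}=2\dot c_j\bn_j+2c_j\dot\bn_j .
\end{equation}
Hence $c_j|\dot\bn_j|\leq b_j:=|\dot v_j|+|\dot v_{j-1}|$, and $|\dot x_j|\leq C(1+b_j)$ at steep indices. Propagating as in \eqref{eq:prop}, with a bounded error at each collision due to $\xi$, we get $|\Pi_j\dot x_j|\leq C(1+\sum_{|i-j|\leq K}b_i)$. So $q_j=\ip{\dot x_j}{\dot v_j}$ satisfies $|q_j|\leq C(1+\sum_{|i-j|\leq K}b_i^2)$. By \eqref{eq:dkick} and the positivity of $A_j^s$,
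\begin{equation}\label{eq:dq}
q_j-q_{j-1}=\tau_{j-1}|\dot v_{j-1}|^2+\ip{\dot x_j}{\dot v_j-\dot v_{j-1}}\geq\tau_{j-1}|\dot v_{j-1}|^2-Cb_j .
\end{equation}
Multiply by $e^{-\ve|j|}$ and sum by parts. The quantity $B=\sum_je^{-\ve|j|}|\dot v_j|^2$ then satisfies $B\leq C\ve B+C+C(B/\ve)^{1/2}$. Fixing a small $\ve$, we see that $B$ is bounded. Thus $\dot\bn_{j_\pm}$ is bounded, and
\[
\dot x_{j_\pm}=(1-s)A_{j_\pm}\dot\bn_{j_\pm}\longrightarrow0\qquad\text{as }s\to1.
\]
For $j_-<j<j_+$ we have $c_j=0$, so $\ip{\dot x_j}{\dot v_j-\dot v_{j-1}}=2\dot c_j\,\xi(\bn_j)$. Summing the equality in \eqref{eq:dq} gives
\[
2F(s)+\sum_{j_-\leq j<j_+}\tau_j|\dot v_j|^2=\ip{\dot x_{j_+}}{\dot v_{j_+-1}}-\ip{\dot x_{j_-}}{\dot v_{j_-}}\longrightarrow0 .
\]
The sum on the left stays bounded away from zero, because
\[
1=\ip{\bn_0}{\dot x_0}=\ip{\bn_0}{\dot x_{j_-}}+\sum_{j_-\leq j<0}\tau_j\ip{\bn_0}{\dot v_j}.
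\]
So $F(s)<0$ for $s$ near $1$. By analyticity, $F^{(k)}(0)\neq0$ for some $k\geq0$.

\smallskip\noindent\emph{Step 2. Realization by tables.}
Let $\psi_\ve$ be supported in the $\ve$-neighbourhoods of $(a_{j_\pm},\bn_{j_\pm})$, with derivatives of order $i$ bounded by $C_i\ve^{2-i}$. Near $\bn_{j_\pm}$, take it equal to $-\frac12\ip{A_{j_\pm}y}{y}$, where $y$ is the projection of the variable onto $\bn_{j_\pm}^\perp$. Consider the reflection law for the table $Q_0+s\psi_\ve+\ve r\xi$. Write the normals as $\exp_{\bn_j}(\ve z_j)$ and divide the equations by $\ve$. The collision points are
\[
x_j+\ve\Big(A_jz_j+s\,\ve^{-1}\nabla\psi_\ve\big(\exp_{\bn_j}(\ve z_j)\big)+r\nabla\xi(\bn_j)+O(\ve)\Big).
\]
Hence the Taylor coefficients of the rescaled equations at $(z,s,r)=0$ are bounded uniformly in $j$ and $\ve$, and their derivative in $z$ is $\cL$. For each fixed $j$, these coefficients converge as $\ve\to0$ to those of the linear system of Step~1, with $r\xi$ in place of $\xi$.

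The Taylor coefficients of the solution $z(s,r)$ are found recursively, by applying $\cL^{-1}$ to polynomial expressions in the lower order ones and in the coefficients of the equations. By Lemma~\ref{lem:linear}, $\cL^{-1}$ preserves bounded pointwise convergence. Therefore
\[
\partial_s^k\partial_rf(s\psi_\ve+r\xi)\big|_{0}=\partial_s^k\partial_r\big[\ve^{-1}f(s\psi_\ve+\ve r\xi)\big]\big|_0\longrightarrow F^{(k)}(0)\neq0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ae}]
The function $f$ is defined in the same way for any solution which is a $\delta_1$-chain of a table in $\cU$. By the recursion just described and the decay of $\cL^{-1}$, its derivatives depend continuously on the table and on the chain, in the product topology. The set $\mathcal Z$ of trajectories of $Q_0$ with $c_0=0$ is compact, and $\bigcup_qV_q$ is dense in $C^\infty(S^{d-1})^D$. So Proposition~\ref{prop:nondeg} provides $q$, $k_1$ and $c>0$ such that, for all pairs (table, solution) close to $\{Q_0\}\times\mathcal Z$, some derivative of $f|_{V_q}$ of order between $1$ and $k_1$ has norm at least $c$.

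On a ball of $V_q$ of fixed radius, some directional derivative $\partial_e^if$ with $1\leq i\leq k_1$ is then bounded away from zero. Van der Corput's sublevel estimate (see \cite{CCW}) and Fubini's theorem give, on this ball,
\begin{equation}\label{eq:sublevel}
{\rm Leb}\{|f|\leq t\}\leq Ct^{1/k_1},\qquad 0<t<1.
\end{equation}
Shrink $\cU$ so that each slice $J=(Q+V_q)\cap\cU$ has diameter less than this radius.

Fix $\vartheta$, a large $k$ and a word $u$. Suppose that $u\in\cB_k(Q_1,\vartheta)$ with $Q_1\in J$. The corresponding trajectory either has $c_0\leq\vartheta^k$, or passes within $\vartheta^k$ of a third scatterer during its flight number $0$. In the second case, insert the nearest point of that scatterer as a new collision, and give it the index $0$. In both cases we get a chain whose defects and whose $|c_0|$ are $O(\vartheta^k)$. Its itinerary on $[-k,k]$ is one of boundedly many words $u'$ determined by $u$.

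For each such $u'$ that occurs, choose one table $Q_1$ and one such chain. Shadow the chain by a solution, and let $f$ be the associated function. If $\cU$ is small and $k$ is large, then by compactness this solution is close to $\mathcal Z$, so \eqref{eq:sublevel} applies. If $u'$ also occurs for $Q_2\in J$, compare the corresponding chain with the continuation to $Q_2$ of our solution. Lemma~\ref{lem:stab} gives $|f(Q_2-Q_1)|\leq C\max(\theta,\vartheta)^k$. Thus there is $\kappa=\kappa(\vartheta)>0$ such that, for all $u$,
\begin{equation}\label{eq:param}
{\rm Leb}\{Q'\in J: u\in\cB_k(Q',\vartheta)\}\leq Ce^{-4\kappa k}.
\end{equation}

Given $b\geq1$ and a positive rational function $p$ on $\cA^b$, let $\Psi_p(u)$ be the product of $p$ over the consecutive complete blocks of length $b$ in $u$. There are countably many such functions. By \eqref{eq:param}, Markov's inequality and the Borel--Cantelli lemma, almost every table in $J$ satisfies, for all $p$ and all rational $\vartheta$,
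\[
\sum_{u\in\cB_k}\Psi_p(u)\leq e^{-3\kappa k}\sum_{|u|=2k+1}\Psi_p(u)\qquad\text{for all large }k.
\]
Finally, given a weight $\Psi$, choose $b$ and $p\geq\Psi|_{\cA^b}$ with $\frac1b\log\sum p\leq P(\Psi)+\kappa/2$. Then $\Psi\leq C\Psi_p$, which gives the inequality of Definition~\ref{def:dioph}. Rational $\vartheta$ suffice, since $\cB_k$ increases with $\vartheta$.
\end{proof}

\section{Cuts and the Markov Structure}\label{sec:cuts}

From now on $Q$ is a fixed Diophantine table. We take $\vartheta=\theta^{1/2}$, with $\theta$ from Lemma~\ref{lem:stab}. We let $\kappa$ be the constant of Definition~\ref{def:dioph}, and $\kappa_1=\kappa/20$. In this section, we show that every invariant measure on $X$ is carried by a Markov structure.

\subsection{Words covered by singular words}

Let $\cN_n(L)$ be the set of words of length $n$ in which the singular subwords of radius at least $L$ cover at least $n/4$ positions.

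\begin{lemma}\label{lem:cover}
For every weight $\Psi$ and all large $L$, we have $\sum_{u\in\cN_n(L)}\Psi(u)\leq Ce^{(P(\Psi)-\kappa_1)n}$.
\end{lemma}

\begin{proof}
A finite family of intervals has a disjoint subfamily covering half of its union. So each $u\in\cN_n(L)$ contains disjoint singular subwords of radius at least $L$ and total length at least $n/8$. There are at most $n/2L$ of them. Given $\ve>0$, for large $L$ their positions can be chosen in at most $Ce^{\ve n}$ ways. Fix the positions and use submultiplicativity. A singular subword of length $l$ contributes at most $e^{(P(\Psi)-\kappa/2)l}$ to the sum, and a gap of length $l$ at most $C_\ve e^{(P(\Psi)+\ve)l}$. For large $L$, the total is at most $Ce^{(P(\Psi)-\kappa/16+3\ve)n}$.
\end{proof}

\subsection{The graph of cuts}

Fix a large $k_0$. For $w\in X$, let $\rho_j(w)$ be the least $k\geq k_0$ such that $w_{[j-k,j+k]}$ is not singular, or $\infty$ if there is none. If $\rho_j$ is finite, it is determined by the letters in $[j-\rho_j,j+\rho_j]$, and $m_j(w)>\vartheta^{\rho_j}$. By Lemma~\ref{lem:stab}, any solution which is a $\delta_0$-chain and has these letters satisfies
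\begin{equation}\label{eq:safe}
m_j>\vartheta^{\rho_j}-C\theta^{\rho_j}>0 .
\end{equation}
Conversely, $\rho_j(w)>k\geq k_0$ implies $m_j(w)\leq C\vartheta^k$. So $w$ is regular if and only if all $\rho_j(w)$ are finite.

We call $t\in\Z$ an \emph{$L$-cut} of $w$ if
\[
\rho_j(w)\leq L+|j-t|\qquad\text{for all }j\in\Z .
\]
Throughout, $L$ is larger than a fixed constant $L_0\geq k_0$.

\begin{lemma}[Splicing]\label{lem:splice}
Let $w,w'\in X$ agree on $[-L,L]$. Suppose that $\rho_j(w)\leq L+|j|$ for $j\leq0$ and $\rho_j(w')\leq L+j$ for $j\geq0$. Let $w''$ equal $w$ on $(-\infty,L]$ and $w'$ on $[-L,\infty)$. Then $w''$ is a regular element of $X$. Moreover $\rho_j(w'')=\rho_j(w)$ for $j\leq0$, and $\rho_j(w'')=\rho_j(w')$ for $j\geq0$.
\end{lemma}

\begin{proof}
The chain which follows $w$ for $j\leq0$ and $w'$ for $j\geq1$ is a $C\theta^L$-chain, by Lemma~\ref{lem:stab}. So it is shadowed by a solution with itinerary $w''$. For $j\leq0$, the letters determining $\rho_j(w)$ lie in $(-\infty,L]$, and similarly for $w'$ when $j\geq0$. By \eqref{eq:safe}, all margins of this solution are positive.
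\end{proof}

We define a directed graph $\Gamma_L$. Its vertices are the words $w_{[-L,L]}$, where $0$ is an $L$-cut of $w\in X$. Its edges are the words $w_{[-L,R+L]}$, where $0$ and $R>0$ are consecutive $L$-cuts. Such an edge has \emph{length} $R$ and goes from $w_{[-L,L]}$ to $w_{[R-L,R+L]}$. There are finitely many vertices and countably many edges.

For $0\leq j\leq R$ we have $\rho_j\leq L+\min(j,R-j)$. So these $\rho_j$ are determined by the edge, and they decide which times in $[0,R]$ are cuts. By Lemma~\ref{lem:splice} and the closedness of $X$, every bi-infinite path in $\Gamma_L$ spells an element of $X$ whose $L$-cuts are exactly the junctions of the path. Thus, up to the shift, bi-infinite paths correspond bijectively to elements of $X$ with infinitely many $L$-cuts in both time directions.

For continuous $g$ on $X$, let $P(g)$ be its topological pressure, and $S_ng=\sum_{i<n}g\circ\sigma^i$.

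\begin{lemma}\label{lem:gap}
Let $g$ be continuous on $X$. For all large $L$:
\begin{enumerate}
\item[a)] the sum of $\sup e^{S_Rg}$ over the edges of length $R$ is at most $Ce^{(P(g)-\kappa_1)R}$;
\item[b)] an ergodic measure $\nu$ with almost surely no $L$-cut satisfies $h_\nu(\sigma)+\int g\,d\nu\leq P(g)-\kappa_1$;
\item[c)] the sum of $e^{S_ng}$ over the $w\in\Fix\sigma^n$ with no $L$-cut is at most $Cne^{(P(g)-\kappa_1)n}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:cover} to the weight $\Psi(u)=\sup_{[u]\cap X}e^{S_{|u|}g}$, for which $P(\Psi)=P(g)$. If $t$ is not a cut, then $\rho_j>L+|j-t|$ for some $j$. So $t$ is covered by the singular subword of radius $L+|j-t|$ centred at $j$.

a) If $0<t<R$ lies between consecutive cuts, then $0<j<R$, and this subword is contained in the edge. So long edges belong to $\cN_{R+2L+1}(L)$.

b) Choose $L'$ such that, with probability at least $0.9$, the origin is covered by a singular subword of radius between $L$ and $L'$. By Birkhoff's theorem, almost surely $w_{[0,n)}\in\cN_n(L)$ for all large $n$. The claim follows from the Shannon--McMillan--Breiman theorem.

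c) Let $n$ be large. If all the covering subwords have radius less than $n/8$, those covering $[n/4,3n/4]$ lie in $[0,n)$. Otherwise some $\rho_j$ exceeds $\lceil n/8\rceil$, and $w$ contains a singular subword of that radius. In both cases a cyclic shift of $w_{[0,n)}$ lies in $\cN_n(L)$.
\end{proof}

Let $Y$ be the set of $w\in X$ with two properties: $w$ has an $L$-cut for some $L$; and for every $L$, each vertex seen at an $L$-cut of $w$ is seen at infinitely many $L$-cuts in both time directions. For $w\in Y$ and large $L$, the path of $w$ lies in one strongly connected component $\cK_L(w)$ of $\Gamma_L$. Regular periodic sequences belong to $Y$.

\begin{proposition}\label{prop:allcuts}
Every invariant probability measure on $X$ gives full measure to $Y$.
\end{proposition}

\begin{proof}
We may assume that $\nu$ is ergodic. The entropy is upper semicontinuous on the subshift $X$, so $h_\nu(\sigma)=\inf_g\{P(g)-\int g\,d\nu\}$, the infimum being over continuous $g$ \cite[Theorem~9.12]{W}. Choose $g$ within $\kappa_1/2$ of the infimum. By Lemma~\ref{lem:gap}(b), $\nu$-almost every $w$ has cuts. Poincar\'e recurrence concludes.
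\end{proof}

Any invariant measure of $T$ or $\phi_t$ induces one on $X$, by recording all tangencies as collisions. Since elements of $Y$ are regular, no such measure charges the orbits with a tangency. On the other orbits the coding is bijective. We may therefore identify the invariant measures of $T$ with those of $\sigma$, and the invariant measures of $\phi_t$ with their suspensions. In particular $P(T,g)=P(g)$.

A \emph{connection} from $w$ to $w'$ is a regular element of $X$ which agrees with $w$ on a left half-line and with $w'$ on a right half-line.

\begin{lemma}\label{lem:conn}
Let $w''$ be a connection from $w\in Y$ to $w'\in Y$. For large $L$, the sequence $w''$ is spelled by a path in $\Gamma_L$ which follows that of $w$ in the far past and that of $w'$ in the far future. Also, if $\cK_L(w)=\cK_L(w')$ for one $L$, then this holds for all larger $L$.
\end{lemma}

\begin{proof}
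Since $w$ has cuts far to the left, $\rho_j(w'')=\rho_j(w)$ for all very negative $j$. Likewise $\rho_j(w'')=\rho_j(w')$ for all large $j$. The remaining $\rho_j(w'')$ are finite, and finitely many. So $0$ is an $L$-cut of $w$, $w'$ and $w''$ for large $L$. The cuts of $w''$ far to the left are then those of $w$, and those far to the right are those of $w'$. For the last assertion, paths in the common component give connections from $w$ to a shift of $w'$, and from $w'$ to a shift of $w$. They also have $L'$-cuts for each $L'\geq L$, and the same argument applies.
\end{proof}

\section{Irreducibility}\label{sec:irred}

The purpose of this section is to prove the following statement. A strongly connected graph is \emph{aperiodic} if the lengths of its closed paths have greatest common divisor one.

\begin{proposition}\label{prop:irred}
If $w,w'\in Y$, then for all large $L$ the components $\cK_L(w)$ and $\cK_L(w')$ coincide and are aperiodic.
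\end{proposition}

We first treat $\musrb$-typical points, and then connect periodic orbits to them.

\subsection{Typical points for the smooth measure}

Let $M_i$ be the connected open set of oriented lines meeting the interior of $B_i$. Such a line represents the particle leaving $B_i$ along it. Then $T$ acts symplectically on $M=\bigsqcup_iM_i$, off its singularities, and $\musrb$ is the normalized symplectic volume. We fix a Riemannian metric on the manifold of lines, and measure perimeters inside the open set $M$.

\begin{lemma}\label{lem:perim}
Let $Z\subset M$ be a Borel set such that the sets $T^nZ$, $n\in\Z$, have uniformly bounded perimeter. Then $Z$ is a union of some of the $M_i$, up to a null set.
\end{lemma}

\begin{proof}
A tangent vector to $M$ is a Jacobi field $J=(y,\dot v)$ along the trajectory, where $y$ is the transverse displacement. The form $\cQ=\ip{y}{\dot v}$ has derivative $|\dot v|^2$ during flights. By \eqref{eq:tan}, it increases at a collision by at least a constant times $c_j|y|^2$. Also $|y|$ is continuous and $\frac{d}{dt}|y|^2=2\cQ$. We evaluate $\cQ(J)$ just after the collision at time $0$. If $J\neq0$, $\cQ(J)\geq0$ and the forward orbit has no tangency, then $|y|$ is nondecreasing, and the steep collisions force $\cQ\to\infty$. Hence $|DT^nJ|\to\infty$. Symmetrically, $|DT^{-n}J|\to\infty$ if $\cQ(J)\leq0$ and the backward orbit has no tangency.

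The lines tangent to a given scatterer form a smooth hypersurface. The vector symplectically dual to its conormal is the Jacobi field with $y=0$ and $\dot v=\bn$ at the point of tangency. For this field, $\cQ<0$ before the tangency and $\cQ>0$ after it. Pulling back from the first tangency, we see that the points with a tangency in the future lie on countably many smooth hypersurfaces, whose conormals are dual to vectors with $\cQ<0$. The same holds for the past, with $\cQ>0$.

Let $\varsigma$ be the perimeter measure of $Z$. By De Giorgi's theorem, it is the Hausdorff measure on the reduced boundary, which has a unit conormal. On any smooth hypersurface, this conormal agrees $\varsigma$-almost everywhere with that of the hypersurface, up to sign \cite[Chapters~2 and~3]{AFP}. Let $J(z)$ be the vector dual to the conormal at $z$. Let $O_n$ be the open set of points with no tangency between times $0$ and $n$. On $O_n$, the map $T^n$ is a symplectic diffeomorphism onto its image. So the perimeter of $T^nZ$ in $T^nO_n$ is comparable to $\int_{O_n}|DT^nJ|\,d\varsigma$, and these integrals are bounded.

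By Fatou's lemma, $\varsigma$-almost every point with $\cQ(J)\geq0$ has a tangency in the future. But at $\varsigma$-almost every such point, $\cQ(J)<0$. The case $\cQ(J)\leq0$ is excluded in the same way. So $\varsigma=0$.
\end{proof}

Call $w,w'\in Y$ \emph{linked} if there are connections from $w$ to $w'$ and from $w'$ to $w$. Consider the equivalence relation that this generates. The shift permutes its classes. Each $w\in Y$ has $0$ as an $L$-cut for large $L$, and two elements with the same vertex at this cut are linked. So there are countably many classes, and they are Borel sets.

\begin{lemma}\label{lem:oneclass}
One class has full $\musrb$-measure.
\end{lemma}

\begin{proof}
Let $z,z'\in M_i\cap Y$ be at a small distance $\ve$. Consider the chain which follows $z$ for $j\leq0$ and $z'$ for $j\geq1$. The point $x_0(z)$ is within $C\ve$ of the line $z'$, and within $C\sqrt\ve$ of $x_0(z')$. So the new flight stays within $C\ve$ of the line $z'$, and its margin is at least $\min(m_0(z),m_0(z'))-C\ve$. The only nonzero defects are $E_0,E_1=O(\ve)$. By Lemmas~\ref{lem:shadow} and~\ref{lem:stab}, the chain is within $C\ve\theta^{|j|}$ of a solution at each index $j$. Exchanging $z$ and $z'$, we conclude that they are linked as soon as
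\[
\min\big(m_j(z),m_j(z')\big)>C'\ve\theta^{|j|}\qquad\text{for all }j .
\]
By invariance, $\musrb(m_j\leq t)=\musrb(m_0\leq t)\leq Ct$.

Let $Z$ be a class, and move the lines by a one-parameter group of Euclidean motions for a time $\ve$. Among the lines that remain in $M_i$, those which enter or leave $Z$ then have measure at most $C\ve\sum_j\theta^{|j|}$. Finitely many such groups span the tangent spaces. So all classes have uniformly bounded perimeter. By Lemma~\ref{lem:perim}, each $M_i$ lies in a single class, up to a null set. Write $[a]$ for the class thus attached to a scatterer $a$. If there is a regular flight from $a$ to $a'$, then $[a']=\sigma[a]$.

The hypersurfaces of lines tangent to two different scatterers are transverse, since the Jacobi fields dual to their conormals vanish at different points. So there is a flight, from $a$ to $a'$ say, with exactly one tangency, at a third scatterer $b$. Nearby lines give regular flights $a\to a'$ and $a\to b\to a'$. Hence $[b]=\sigma[a]=[a']=\sigma[b]$, so $[b]$ is invariant. Any two scatterers are joined by a sequence of regular flights, as one sees along a generic line meeting both. So all the classes $[a]$ equal $[b]$.
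\end{proof}

\subsection{Connecting periodic orbits to typical points}

The stable and unstable manifolds of a periodic orbit are null sets, so Lemma~\ref{lem:oneclass} says nothing about them. We will use the Diophantine condition for a weight adapted to $\musrb$. Write $[u]$ for the cylinder of a word $u$.

\begin{lemma}\label{lem:srb}
There is a weight $\Psi$ such that:
\begin{enumerate}
\item[a)] $\musrb[u]\leq\Psi(u)$ for every word $u$;
\item[b)] $\Psi(u)\leq C_\eta\,\musrb[u]$ if $u=w_{[0,n)}$, where $w\in X$ and $m_j(w)\geq\eta\vartheta^{\min(j,n-j)}$ for $0\leq j\leq n$;
\item[c)] $P(\Psi)\leq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:mono}, a regular trajectory segment with itinerary $u$, $|u|=n$, is determined by $(\bn_0,\bn_n)$. We compute $\musrb$, which is proportional to $c_0\,dx_0\,dv_0$, in these coordinates. The map $(\bn_0,\dots,\bn_n)\mapsto(x_0,v_0,E_1,\dots,E_{n-1})$ has a block triangular derivative. Its diagonal blocks have determinants $\det A_0$ and $c_j\tau_{j-1}^{1-d}\det A_j$, $1\leq j\leq n$, up to sign. The map to $(\bn_0,\bn_n,E_1,\dots,E_{n-1})$ has Jacobian $|\det\cL_{[1,n-1]}|$. Taking the ratio, we get, up to a normalizing constant,
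\begin{equation}\label{eq:density}
d\musrb=G\prod_{j=0}^nc_j\;d\bn_0\,d\bn_n,\qquad G=\frac{\prod_{j=0}^n\det A_j\,\prod_{j=0}^{n-1}\tau_j^{1-d}}{|\det\cL_{[1,n-1]}|}.
\end{equation}

Two matrices with bounded inverses, whose difference has bounded trace norm, have comparable determinants. With Lemma~\ref{lem:linear}, this has two consequences. First, if a segment is split in two, then $G$ is comparable to the product of its values on the two parts, since splitting is a bounded perturbation of bounded rank. Second, the values of $G$ on two segments with the same itinerary are comparable, since $\sum_j|\bn_j-\bn_j'|\leq C$ by Lemma~\ref{lem:stab}.

For nonempty $u$, let $\Psi(u)=C_0\sup G\prod_{j=1}^{n-1}c_j$, where the supremum is over the trajectories in $[u]$, and is zero if there are none. For large $C_0$, this is submultiplicative and satisfies a).

Under the assumption of b), put $d_j=\min(j,n-j)$. Any trajectory in $[u]$ has
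\[
|c_j/c_j(w)-1|\leq C\eta^{-1}(\theta/\vartheta)^{d_j},
\]
which is summable in $j$. So $\Psi(u)\leq C_\eta G(w)\prod_jc_j(w)$. By Lemma~\ref{lem:shadow}(b), moving $\bn_0$ and $\bn_n$ by less than a small multiple of $\eta$ gives regular segments with itinerary $u$, on which $\prod_jc_j\geq C^{-1}\prod_jc_j(w)$. Integrating \eqref{eq:density} over them proves b).

For c), suppose that $P=P(\Psi)>0$, and fix $L$ as in Lemma~\ref{lem:cover}. Let $n$ be large, and let $u\notin\cN_n(L)$ occur in $X$. There are positions $s$ and $t\geq s+n/2$ in $u$, at distance at least $L$ from its ends, which are not covered by any singular subword of radius at least $L$. For $s\leq j\leq t$, the subword of radius $L+\min(j-s,t-j)$ centred at $j$ covers $s$ or $t$, so it is not singular. Thus b) applies to $u_{[s,t)}$ with $\eta=\vartheta^L$. For fixed $s,t$, the weights of these middle parts sum to at most $C_\eta$. Therefore
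\[
e^{Pn}\leq\sum_{|u|=n}\Psi(u)\leq Ce^{(P-\kappa_1)n}+Cn^2e^{2Pn/3},
\]
which is false for large $n$.
\end{proof}

\begin{lemma}\label{lem:periodic}
Let $w^*\in X$ be regular and periodic. The set of $z$ such that there is a connection from $w^*$ to $z$ has positive $\musrb$-measure. The same holds for connections from $z$ to $w^*$.
\end{lemma}

\begin{proof}
Let $\Psi'(u)$ be the maximum of $\Psi(u'')$ over the decompositions $u=u'u''$ in which $u'$ is a subword of $w^*$; either part may be empty. Then $\Psi'\geq\Psi$, and $\Psi'\geq1$ on subwords of $w^*$. It follows that $\Psi'$ is a weight. By Lemma~\ref{lem:srb}(c), $P(\Psi')\leq0$.

Let $L$ be large and $u^*=w^*_{[-L,L]}$. Consider $z$ with $z_{[-L,L]}=u^*$. By Lemma~\ref{lem:splice}, there is a connection from $w^*$ to $z$ unless $\rho_j(z)>L+j$ for some $j\geq0$. In that case $z_{[-L,L+2j]}$ is a word of $\cB_{L+j}$ of the form $u^*u''$. The margins of $w^*$ are bounded below, so Lemma~\ref{lem:srb} gives, with $C$ independent of $L$,
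\[
\musrb[u^*u'']\leq\Psi(u^*)\Psi(u'')\leq C\musrb[u^*]\,\Psi'(u^*u'').
\]
By the Diophantine condition, the exceptional $z$ have measure at most
\[
C\musrb[u^*]\sum_{k\geq L}\sum_{u\in\cB_k}\Psi'(u)\leq C\musrb[u^*]\sum_{k\geq L}e^{-\kappa k}.
\]
For large $L$, this is less than $\musrb[u^*]$. The second assertion follows by time reversal.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:irred}]
Let $Z$ be the class of full measure, and fix $z\in Z$. By Lemma~\ref{lem:conn}, any two elements of $Z$ have the same component for large $L$. By Lemma~\ref{lem:periodic}, every regular periodic sequence also has component $\cK_L(z)$ for large $L$. For any $w\in Y$, the component $\cK_L(w)$ contains a closed path, which spells such a sequence. By the last assertion of Lemma~\ref{lem:conn}, $\cK_L(w)=\cK_L(z)$ for large $L$.

Let $p$ be the period of $\cK_L(z)$. There is a function $\chi$ from its vertices to $\Z/p\Z$ which increases by $R$ along each edge of length $R$. For a sequence spelled by a path in this component, the value of $\chi$ at a cut $t$, minus $t$, does not depend on $t$. Call it the phase. By Lemma~\ref{lem:conn}, linked sequences have the same phase when $L$ is large. Since $Z$ is invariant, $z$ and $\sigma z$ are joined by finitely many links. Their phases differ by $1$, so $p=1$.
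\end{proof}

\section{The Measure $\mu_g$}\label{sec:measure}

In this section, we prove Theorem~\ref{thm:map}. Let $g$ be H\"older on $X$, let $P=P(g)$, and take $L$ large enough for Lemma~\ref{lem:gap}.

Let $\cK$ be a strongly connected subgraph of $\Gamma_L$ containing a closed path. Its paths form a Markov shift on the countable set of edges. This shift is finitely irreducible, since there are finitely many vertices. The induced potential $S_Rg-sR$ has exponentially decaying variations, and by Sinai's lemma it is cohomologous to a one-sided potential. By Lemma~\ref{lem:gap}(a), it is summable for $s>P-\kappa_1$.

We use the following facts on summable H\"older potentials on finitely irreducible shifts \cite[Chapter~2]{MU}. The pressure $p_\cK(s)$ is finite. There is a unique invariant Gibbs measure, and it is the unique equilibrium state among the measures for which the potential is integrable. The pressure is real analytic along affine families of such potentials, and $p_\cK'(s)$ is minus the mean of $R$ for the Gibbs measure.

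Let $\nu$ be an invariant measure on $X$ carried by the paths of $\cK$, and $\hat\nu$ the induced measure. The formulas of Kac and Abramov give
\[
h(\hat\nu)+\int(S_Rg-sR)\,d\hat\nu=\Big(h_\nu(\sigma)+\int g\,d\nu-s\Big)\int R\,d\hat\nu .
\]
The Gibbs measure has $\int R<\infty$, so it is of the form $\hat\nu$. Hence $p_\cK(P)\leq0$, and
\begin{equation}\label{eq:dicho}
\text{$\cK$ carries exactly one equilibrium state of $g$ if $p_\cK(P)=0$, and none otherwise.}
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:map}]
By Theorem~\ref{thm:ae}, it suffices to treat our Diophantine table. Since $X$ is a subshift, $g$ has equilibrium states, and their ergodic components are equilibrium states. By Propositions~\ref{prop:allcuts} and~\ref{prop:irred}, any two ergodic ones are carried by the same aperiodic component $\cK$ of $\Gamma_L$ when $L$ is large. By \eqref{eq:dicho}, they coincide. This proves existence and uniqueness of $\mu_g$.

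(i) Fix a vertex $\mathsf v$ of $\cK$. Condition on any finite path. By the Gibbs property and Lemma~\ref{lem:gap}(a), the next edge has length $R$ with probability at most $Ce^{-\kappa_1R}$. Also, $\mathsf v$ is reached within a bounded number of edges with probability bounded below. So the first return time to $\mathsf v$ has an exponential moment. The first return loops at $\mathsf v$ form a full shift, on which $\mu_g$ induces a Gibbs measure, and their lengths have greatest common divisor one. This is a Young tower with exponential tails, so correlations of H\"older functions on $X$ decay exponentially \cite{Y1,Y2}.

Subdividing each edge of $\cK$ into unit steps gives a topologically mixing countable Markov shift $\Sigma$, with an injective H\"older map to $X$. The measure $\mu_g$ is an equilibrium state of a bounded H\"older potential on $\Sigma$. Such measures are Bernoulli \cite[Theorem~3.1]{Sa}.

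(ii) On an edge of length $R$ we have $\rho_j\leq L+R$. So $\mu_g(\rho_0>k)$ is exponentially small in $k$, and the bound on the margin follows from $m_0>\vartheta^{\rho_0}$. Next, let $w\in Y$. For large $L$, the measure $\mu_g$ is carried by $\cK_L(w)$ and charges each of its finite paths. So $w$ lies in the support of $\mu_g$. Since $\musrb(Y)=1$, this support is the whole phase space.

(iii) It is enough to work near $t=0$. By Lemma~\ref{lem:gap}(b), for small $|t|$ the equilibrium state of $g+tg'$ has $L$-cuts, with $L$ independent of $t$. So it is carried by one of the finitely many components of $\Gamma_L$. The induced pressures $p_{\cK'}(s,t)$ are analytic near $(P,0)$. By \eqref{eq:dicho} and uniqueness, they are negative there for $\cK'\neq\cK$. Hence $s=P(g+tg')$ solves $p_\cK(s,t)=0$. The implicit function theorem applies, because $\partial_sp_\cK<0$.

It remains to prove \eqref{eq:fix}, for which we take $g=0$. All periodic orbits are regular, by Proposition~\ref{prop:allcuts}. By Lemma~\ref{lem:gap}(c), those with no $L$-cut contribute only to the error term. Let $\mathbf A(\zeta)$ be the finite matrix whose $(\mathsf v,\mathsf v')$ entry is the sum of $\zeta^R$ over the edges from $\mathsf v$ to $\mathsf v'$. It is holomorphic for $|\zeta|<e^{-h_*+\kappa_1}$. If $N_n$ is the number of $w\in\Fix\sigma^n$ with $L$-cuts, then
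\[
\exp\sum_{n\geq1}\frac{N_n}{n}\zeta^n=\frac1{\det(I-\mathbf A(\zeta))}.
\]
At $\zeta=e^{-h_*}$, the block of $\mathbf A$ corresponding to $\cK$ has spectral radius $1$, and the other diagonal blocks have smaller spectral radius. By the Perron--Frobenius theorem and aperiodicity, the determinant has a simple zero at $e^{-h_*}$ and no other zero in $|\zeta|\leq e^{-h_*}$. Its logarithmic derivative then gives $N_n=e^{nh_*}+O(e^{n(h_*-\ve)})$.
\end{proof}

\section{The Billiard Flow}\label{sec:flow}

In this section, we prove Theorem~\ref{thm:flow}. We first exclude arithmetic lengths, by a convexity argument close to one of Stoyanov \cite{St2}.

A shortest segment between two scatterers, of length $\tau_*$, gives a regular orbit $w^*$ of period two. By Proposition~\ref{prop:irred}, there is a regular trajectory $w^h$, not a shift of $w^*$, which agrees with shifts of $w^*$ on both half-lines. Let $\mathsf v=w^*_{[-L,L]}$, which is a vertex of $\Gamma_L$ for large $L$.

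\begin{lemma}\label{lem:lengths}
For large $L$, the lengths of the periodic orbits whose paths visit $\mathsf v$ generate a dense subgroup of $\R$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:conn}, both $w^h$ and its time reversal give closed paths through $\mathsf v$. Take a finite piece of the sequence of scatterers of $w^h$ which begins and ends with a long alternation between two scatterers. Extend the final alternation by $n$ more terms. Running through this list forwards and then backwards gives a periodic itinerary, which is spelled by a closed path through $\mathsf v$.

By uniqueness in Lemma~\ref{lem:stab}, its trajectory is symmetric under time reversal. So it hits the first and last scatterers of the list perpendicularly. Half of this orbit then satisfies the first order conditions for minimizing the convex function $\sum_j|x_{j+1}-x_j|$ over $x_j\in a_j$, with free ends. Hence the orbit has length $2\ell_n$, where $\ell_n$ is this minimum.

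Deleting the last segment of a minimizer shows that $\ell_{n+1}>\ell_n+\tau_*$. The inequality is strict because that segment is not the one of $w^*$. Adding a segment shows that $\ell_{n+1}\leq\ell_n+\tau_*+C\theta^n$, by Lemma~\ref{lem:stab}. So the group contains the positive numbers $2\ell_{n+1}-2\ell_n-2\tau_*$, which tend to zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flow}]
Let $\tilde g$ be H\"older on $Q\times S^{d-1}$, with pressure $\tilde P$ for the flow. Then
\[
g=\int_0^{\tau}\tilde g\circ\phi_t\,dt-\tilde P\tau
\]
is H\"older on $X$. By Abramov's formula, $P(g)=0$, and the equilibrium states of $\tilde g$ are the normalized suspensions of those of $g$. So there is exactly one, namely the suspension $\bar\mu_g$ of $\mu_g$, and it has full support. A collision multiplies the norm of the derivative of the flow by at most $C/c_j$. So $\log\|D\phi_t\|$ is integrable, by Theorem~\ref{thm:map}(ii).

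The measure $\bar\mu_g$ is an equilibrium state of a bounded H\"older potential for the suspension flow over $\Sigma$ with roof $\tau$. Such a measure is Bernoulli unless the roof is arithmetic, in which case all periods lie in a discrete subgroup of $\R$ \cite{LLS}. Lemma~\ref{lem:lengths} excludes this.

We turn to periodic orbits, with $\tilde g=0$ and $g=-h\tau$. We use \cite[Theorem~A]{BCKM}, which gives the following for a one-sided full shift on countably many symbols. Let $r$ be a locally H\"older function whose Birkhoff sums are eventually positive, and whose periods do not generate a cyclic group. Suppose that $-hr$ has pressure zero, and that the series $\sum_{\text{symbols}}e^{-s\sup r}$ has its critical exponent in $(0,h)$. Then the number of primitive periodic orbits with period at most $t$ for $r$ is asymptotic to $e^{ht}/ht$.

Take as symbols the first return loops at $\mathsf v$, and let $r$ be a one-sided function cohomologous to the induced flight time. Lemma~\ref{lem:lengths} gives the condition on periods. The measure induced by $\mu_g$ is the Gibbs measure of $-hr$, with pressure zero. Its exponential tails show that the series converges for some $s<h$.

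The series diverges for small $s>0$. Indeed, fix one value $L_1$ for which $w^h$ gives a closed path, and concatenate this path freely with the same path lengthened by one period of $w^*$. This yields exponentially many trajectories with $L_1$-cuts at bounded gaps, which follow $w^*$ only for bounded times. For large $L$ they avoid $\mathsf v$, so they extend to exponentially many first return loops. The periodic orbits visiting $\mathsf v$ therefore obey the stated asymptotics.

The other periodic orbits $\gamma$ either have no $L$-cut, or lie in one of the finitely many strongly connected components $\cK'$ of $\Gamma_L$ with $\mathsf v$ removed. Since $\mu_g$ visits $\mathsf v$, \eqref{eq:dicho} gives $p_{\cK'}(0)<0$. Hence $p_{\cK'}(-\ve)<0$ for small $\ve>0$. Together with Lemma~\ref{lem:gap}(c), this shows that $\sum_\gamma e^{-(h-\ve')\,{\rm length}(\gamma)}<\infty$ over these orbits, for some $\ve'>0$. So only $O(e^{(h-\ve')t})$ of them have length at most $t$.
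\end{proof}

\end{document}
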